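# The generalized Springer correspondence for Lie algebras in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in arbitrary characteristic $p$. We prove that nearby cycles identify the equivariant derived category of the nilpotent cone of $\mathfrak g$, of $\mathfrak g^*$, or of any other reduction of the adjoint representation, with an explicit direct summand of the same category in characteristic zero. This gives the generalized Springer correspondence, and the classification and cleanness of cuspidal sheaves, for all $p$. No classification of orbits in characteristic $p$ is used, and their finiteness is a consequence. We also prove that every sheet of $\mathfrak g$ contains exactly one nilpotent orbit, and that the modality of any representation of a reductive group is unchanged by reduction modulo $p$.

## 1. Introduction

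### Previous results

Lusztig established the generalized Springer correspondence for unipotent classes in all characteristics [Lu1]. In good characteristic it transfers to the Lie algebra. Cleanness of cuspidal sheaves, their behaviour under Fourier transform, and the block decomposition of the derived category are known in characteristic zero and in good or large characteristic [Lu2, Lu3, Le, Mi, RR].

In bad characteristic this transfer fails: the unipotent variety and the nilpotent cones of $\mathfrak g$ and $\mathfrak g^*$ can all have different numbers of orbits. The nilpotent orbits were classified case by case [He, Sp1, Sp2, HS, LS, X2, X3], originally by computer in types $E_7$ and $E_8$. Their finiteness was obtained from these classifications.

The ordinary Springer correspondence was constructed by Kato [Ka] and Xue [X1, X2] for classical types in characteristic 2, by Xue [X4] for exceptional types, and by Antor [An] for an exotic cone of type $F_4$. Xue [X1] showed that there are no cuspidal local systems in types $B,C,D$ when $p=2$. She also pointed out that Spaltenstein's tables suggest that one exists in type $F_4$.

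### New results

Let $\mathfrak o$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Subscripts $\eta$ and $s$ denote base change to $\bar K$ and $k$. Let $G$ be a split connected reductive group over $\mathfrak o$, with maximal torus and Borel subgroup $T\subset B$ and Weyl group $W$. A *representation* is a $G$-module that is finite and free over $\mathfrak o$, regarded as an affine space. Sheaves have coefficients in $\Lambda=\bar{\mathbb Q}_\ell$, with $\ell$ invertible in $k$, and $D(-)$ is the bounded constructible derived category. We ignore Tate twists.

Except in Theorem B and §§2–3, assume $\operatorname{char}K=0$ and $\operatorname{char}k=p>0$.

Say that a representation $V$ is of *adjoint type* if its nonzero weights are the roots, each with multiplicity one. Equivalently, $V_K$ is the sum of $[\mathfrak g_K,\mathfrak g_K]$ and a trivial module. The main examples are $\mathfrak g$ and $\mathfrak g^*$, for any isogeny type. Let $V^+$ be the sum of the positive root spaces and put $\mathcal N=G\cdot V^+$. By the Hilbert–Mumford criterion, $\mathcal N_\eta$ and $\mathcal N_s$ are the nullcones. Put
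$$\mathcal D_\eta=D([\mathcal N_\eta/G_\eta]),\qquad \mathcal D_s=D([\mathcal N_s/G_s]).$$

In characteristic zero there is an orthogonal decomposition $\mathcal D_\eta=\bigoplus\mathcal D_{L,c}$ into *blocks*. It is indexed by the conjugacy classes of pairs $(L,c)$, where $L$ is a Levi subgroup and $c$ is a simple cuspidal perverse sheaf on the nilpotent cone of $L_\eta$. Let $f(L)$ be the determinant of the Cartan matrix of $L$, with $f(T)=1$.

**Theorem A.** *Let $V$ be of adjoint type and let $p$ be any prime.*

1. *The nearby cycles functor $\Psi$ kills $\mathcal D_{L,c}$ if $p\mid f(L)$. It restricts to a perverse t-exact equivalence*
$$\Psi:\bigoplus_{(L,c):\ p\nmid f(L)}\mathcal D_{L,c}\ \xrightarrow{\ \sim\ }\ \mathcal D_s,$$
*compatible with parabolic induction and restriction.*
2. *The cone $\mathcal N_s$ has finitely many orbits. The pairs $(\mathcal O,\mathcal L)$, consisting of an orbit and an irreducible equivariant local system on it, are in bijection with*
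$$\coprod_{(L,c):\ p\nmid f(L)}\operatorname{Irr}(N_G(L)/L).$$
3. *If $p\mid f(G)$, there are no simple cuspidal perverse sheaves on $\mathcal N_s$. Otherwise $\Psi$ puts them in bijection with those on $\mathcal N_\eta$, preserving the dimension of the support. They are all clean.*
4. *Suppose that $G$ is semisimple and $V_K\cong\mathfrak g_K$. Then every simple cuspidal perverse sheaf on $V_s$ has nilpotent support, and so does its Fourier transform.*

For example, in types $G_2,F_4,E_8$ the only cuspidal data have $L=T$ or $L=G$. So there is exactly one cuspidal pair in every characteristic, and $\mathcal D_s\simeq\mathcal D_\eta$. This holds even though the orbits differ: the Lie algebra of type $F_4$ has 16 nilpotent orbits in characteristic zero and 22 in characteristic 2.

Where the orbits and their component groups have been tabulated, the finiteness and the number of pairs in (2) were of course known. To my knowledge, the equivalence (1), the cleanness and Fourier statements in this generality, and a uniform proof of finiteness are new.

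The method also applies to arbitrary representations. The *modality* of an action on a variety $X$ is the maximal number of parameters in a family of orbits:
$$\operatorname{mod}(X)=\max_j\big(\dim\{x:\dim Gx=j\}-j\big).$$
It is zero exactly when there are finitely many orbits.

**Theorem B.** *For any $\mathfrak o$ and any representation $V$ of $G$, we have $\operatorname{mod}(V_s)=\operatorname{mod}(V_\eta)$. In particular, $V_s$ has finitely many orbits if and only if $V_\eta$ does. Over a fixed algebraically closed field, the modality of a module for a connected reductive group depends only on its formal character.*

For representation spaces of quivers, independence of the characteristic is due to Kac [Kac]. The theorem fails for non-reductive groups, as the action $(x,y)\mapsto(x+pty,y)$ of $\mathbb G_a$ shows.

A *sheet* of $\mathfrak g_s$ is an irreducible component of a set $\{x:\dim Gx=d\}$.

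**Theorem C.** *In every characteristic, every sheet of $\mathfrak g_s$ contains exactly one nilpotent orbit.*

This was known in characteristic zero [BK] and in good characteristic (see [PS]). The bad characteristic problem goes back to Spaltenstein [Sp1], who treated the classical groups.

### Method

The key fact is that the diagonal of the stack $[V/G]$ is locally acyclic over $\mathfrak o$ (Theorem 2.1). The idea of controlling a specialization functor through the diagonal is due to Gaitsgory and Raskin [GR], who used it for $\mathrm{Bun}_G$. Here it shows that every cuspidal sheaf in characteristic $p$ comes from characteristic zero (§5). In §6 we determine which cuspidal sheaves survive, using Lusztig's characteristic zero list.

## 2. The diagonal is locally acyclic

Let $\Psi:D(X_\eta)\to D(X_s)$ be the nearby cycles functor. It commutes with smooth pullback, proper pushforward, Verdier duality $\mathbb D$ and external products, and it is perverse t-exact [Il, §4]. It extends to quotient stacks by smooth descent. It is unchanged when $\mathfrak o$ is replaced by a finite extension.

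Call a complex $M$ on $X$ *locally acyclic* if the natural map $M_s\to\Psi M_\eta$ is an isomorphism. This condition is local for the smooth topology, and it is preserved by cones and by proper pushforward. It holds for local systems on smooth $\mathfrak o$-schemes.

It also holds for $\iota_!\Lambda$ when $\iota$ is the inclusion of the complement of a relative simple normal crossings divisor in a smooth $\mathfrak o$-scheme. Indeed, $\iota_!\Lambda$ is resolved by the constant sheaves on the intersections of components of the divisor, and these intersections are smooth.

**Theorem 2.1.** *Let $V$ be any representation, and let*
$$a:G\times V\to V\times V,\qquad a(g,x)=(x,gx).$$
*Then $a_!\Lambda$ is locally acyclic. Equivalently, $\Delta_!\Lambda$ is locally acyclic, where $\Delta$ is the diagonal of $[V/G]$.*

*Proof.* The two assertions are equivalent because $a$ is the base change of $\Delta$ to $V\times V$.

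*Step 1: the torus.* Let $\alpha_1,\dots,\alpha_r$ be the simple roots, and consider
$$a_T:T\times V\to\mathbb A^r\times V\times V,\qquad (t,x)\mapsto\big((\alpha_i(t)^{-1})_i,\ x,\ tx\big).$$
We claim that $a_{T!}\Lambda$ is locally acyclic.

Choose a weight basis of $V$, with weights $\chi_1,\dots,\chi_n$. Choose a smooth complete fan such that each $\alpha_i$ and each $\chi_j$ is either nonnegative or nonpositive on each cone. The associated toric scheme $\bar T$ is smooth and proper over $\mathfrak o$, with relative simple normal crossings boundary. Each of our characters extends to a morphism $\bar T\to\mathbb P^1$.

Pulling back the tautological line bundle by $\chi_j$ gives a line subbundle of $\bar T\times\mathbb A^2$. Its fibre at $t\in T$ is the graph of multiplication by $\chi_j(t)$. The sum of these line bundles is a vector subbundle $E\subset\bar T\times V\times V$.

The inclusion $\iota:T\times V=E|_T\to E$ is the complement of a relative simple normal crossings divisor, and the map $E\to(\mathbb P^1)^r\times V\times V$ is proper. So the pushforward of $\iota_!\Lambda$ is locally acyclic. Its restriction to $\mathbb A^r\times V\times V$ is $a_{T!}\Lambda$, which proves the claim.

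*Step 2: the group.* Let $\bar G$ be the wonderful compactification of $G_{\rm ad}$ over $\mathfrak o$; see [DS] and [Li, Theorem 1.1 and §1.2]. It is projective and carries an action of $G\times G$. It has an open cell
$$\Omega=U^-\times\mathbb A^r\times U^+$$
whose translates cover it, where $U^\pm$ are the unipotent radicals of $B$ and its opposite. The preimage of $\Omega$ in $G$ is $U^-TU^+$, and $T$ maps to $\mathbb A^r$ by the characters $\alpha_i^{-1}$.

Let $\bar a:G\times V\to\bar G\times V\times V$ send $(g,x)$ to $(\bar g,x,gx)$. Since $\bar G$ is proper, it suffices to show that $\bar a_!\Lambda$ is locally acyclic. The map $\bar a$ is $G\times G$-equivariant and $G(\mathfrak o)\to G(k)$ is surjective, so it suffices to work over $\Omega$.

There, write $g=u^-tu^+$ and change the coordinates $(x,y)$ on $V\times V$ to $(u^+x,(u^-)^{-1}y)$. Then $\bar a$ becomes $\mathrm{id}_{U^-\times U^+}\times a_T$, and Step 1 applies. ∎

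## 3. Proof of Theorem B

For $t\in\{\eta,s\}$, let $V_t^j$ and $V_t^{\le j}$ be the loci where the orbit dimension is $j$ and at most $j$, respectively. Then
$$\operatorname{mod}(V_t)=\max_j(\dim V_t^{\le j}-j).$$
Stabilizer dimension is upper semicontinuous, so the sets $V_t^{\le j}$ are the fibres of a closed cone in $V$. Semicontinuity of fibre dimension along the zero section gives $\operatorname{mod}(V_s)\ge\operatorname{mod}(V_\eta)$.

For the reverse inequality, define
$$n(M)=\max_i\big(i+\dim\operatorname{supp}\mathcal H^iM\big).$$
This is the least $n$ with $M\in{}^pD^{\le n}$. The image of $a_t$ is the disjoint union of the constructible sets
$$R^j=\{(x,y):x\in V_t^j,\ y\in Gx\},\qquad \dim R^j=\dim V^j_t+j.$$
At a point of $R^j$, the stalk of $a_{t!}\Lambda$ is the compactly supported cohomology of a coset of a stabilizer. Its top nonzero degree is $2(\dim G-j)$. Hence
$$n(a_{t!}\Lambda)=2\dim G+\operatorname{mod}(V_t).$$
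By Theorem 2.1, $a_{s!}\Lambda\cong\Psi(a_{\eta!}\Lambda)$. Since $\Psi$ is t-exact, $\operatorname{mod}(V_s)\le\operatorname{mod}(V_\eta)$.

Finally, let $M$ be a module over $k$. The Rees module of a composition series is a representation over $k[[z]]$. Its generic fibre is $M\otimes k((z))$ and its special fibre is the semisimplification of $M$. Modality is invariant under extension of algebraically closed fields. So $M$ has the same modality as its semisimplification, which is determined by the character. ∎

## 4. Induction, restriction, and characteristic zero

From now on $V$ is of adjoint type. We use the self-dual perverse t-structure on quotient stacks, and write $\operatorname{Hom}^\bullet(A,A')=\bigoplus_i\operatorname{Hom}(A,A'[i])$.

### 4.1. The functors

A cocharacter $\lambda$ of $T$ defines a parabolic subgroup $P=LU$. Let $V_P$, $V_L$ and $V_U$ be the sums of the weight spaces on which $\lambda$ is nonnegative, zero and positive, respectively. Then $V_L$ is of adjoint type for $L$; write $\mathcal N_L$ for its nullcone. Consider
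$$[V_L/L]\xleftarrow{\ q\ }[V_P/P]\xrightarrow{\ \pi\ }[V/G].$$
The map $\pi$ is representable and proper. The map $q$ is smooth of relative dimension $\dim V_U-\dim U=0$. On either geometric fibre, the functor $\operatorname{Ind}_P=\pi_*q^*$ therefore has right adjoint $\operatorname{Res}_P=q_*\pi^!$ and left adjoint $\operatorname{Res}'_P=q_!\pi^*$.

Write $i:V_P\to V$ and $\tilde q:V_P\to V_L$ for the inclusion and the projection. On underlying complexes, the two adjoints are $\tilde q_*i^!$ and $\tilde q_!i^*$, both shifted by $2\dim U$. We use two facts about these hyperbolic localization functors.

* **(H1)** If $P^-$ is the opposite parabolic, the underlying complexes of $\operatorname{Res}_PF$ and $\operatorname{Res}'_{P^-}F$ are isomorphic (Braden [Br]).
* **(H2)** The base change map $\Psi\operatorname{Res}_P\to\operatorname{Res}_P\Psi$ is an isomorphism (Richarz [Ri, Corollary to Theorem B], which passes from torsion coefficients to $\Lambda$ as usual).

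Smooth and proper base change give $\operatorname{Ind}_P\Psi\cong\Psi\operatorname{Ind}_P$, and the map in (H2) is obtained from this isomorphism by adjunction. Thus $\Psi$ is compatible with the adjunction isomorphism
$$\operatorname{Hom}^\bullet(\operatorname{Ind}_PA,F)\cong\operatorname{Hom}^\bullet(A,\operatorname{Res}_PF).\tag{1}$$

All three functors preserve nilpotent supports. For induction this follows from $\mathcal N_L+V_U\subset\mathcal N$. For the restrictions, taking limits under $\lambda$ gives $\tilde q(\mathcal N\cap V_P)\subset\mathcal N\cap V_L$, so it suffices to see that $\mathcal N\cap V_L\subset\mathcal N_L$. If $x\in\mathcal N\cap V_L$, the nonempty projective variety $\{gB:g^{-1}x\in V^+\}$ is stable under $\lambda$. It therefore has a fixed point, necessarily of the form $l\dot wB$ with $l\in L$ and $w\in W$. Then $l^{-1}x\in V_L\cap\dot wV^+\subset\mathcal N_L$.

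An equivariant complex is *cuspidal* if $\operatorname{Res}_P$ kills it for all $P\ne G$. By (H1) one may equally use $\operatorname{Res}'_P$. So cuspidal complexes are orthogonal, on both sides, to complexes induced from proper parabolics. Cuspidality is preserved by $\mathbb D$, by external products, and by $\Psi$.

### 4.2. Results in characteristic zero

We use the following theorems over $\bar K$; see [Lu1, Lu2, RR] and [Ac, Chapter 8].

* **(Z1)** Induction takes semisimple perverse sheaves on $\mathcal N_{L,\eta}$ to semisimple perverse sheaves on $\mathcal N_\eta$. Every simple perverse sheaf in $\mathcal D_\eta$ is a summand of $\operatorname{Ind}_Pc$ for a cuspidal datum $(L,c)$, unique up to conjugacy. Moreover $\operatorname{End}(\operatorname{Ind}_Pc)\cong\Lambda[N_G(L)/L]$.
* **(Z2)** Let $\mathcal D_{L,c}$ be the thick subcategory generated by $\operatorname{Ind}_Pc$. Then $\mathcal D_\eta$ is the orthogonal direct sum of the $\mathcal D_{L,c}$.
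* **(Z3)** A simple cuspidal perverse sheaf $c\in\mathcal D_\eta$ is clean: it is both the $!$-extension and the $*$-extension of a shifted local system on an orbit. If $G$ is semisimple, the stabilizers on this orbit have unipotent identity component, and so $\operatorname{Hom}^\bullet(c,c)=\Lambda$.

The next lemma is a weak form of results of Lusztig, Mirković and Gunningham [Lu3, Mi, Gu].

**Lemma 4.1.** *Suppose that $G$ is semisimple and $V_K\cong\mathfrak g_K$. Let $\mathcal I\subset D([V_\eta/G_\eta])$ be the thick subcategory generated by complexes induced from proper parabolics. Every object of $D([V_\eta/G_\eta])$ is the direct sum of an object of $\mathcal I$ and finitely many shifts of simple cuspidal perverse sheaves on $\mathcal N_\eta$.*

*Proof.* By orthogonality, (Z2) and (Z3), such direct sums form a thick subcategory. It contains $\mathcal D_\eta$ by (Z1).

For a proper Levi subgroup $L$, let $\mathfrak z^\circ$ be the set of central elements of $\mathfrak l$ whose centralizer is exactly $L$, and put $X_L=\mathfrak z^\circ+\mathcal N_L$. The locally closed sets $Y_L=G\cdot X_L$ stratify $\mathfrak g_\eta\setminus\mathcal N_\eta$. It suffices to show that the extension by zero of any equivariant complex $F$ on $Y_L$ lies in $\mathcal I$.

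For $x\in X_L$, the group $U$ acts simply transitively on $x+\mathfrak u$. Hence $q$ is an isomorphism over $[X_L/L]$. There, $\pi$ becomes the finite étale cover $\rho:[X_L/L]\to[Y_L/G]$ with group $N_G(L)/L$. So the extension by zero of $\rho_*\rho^*F$ is induced from $P$, and $F$ is a direct summand of $\rho_*\rho^*F$. ∎

## 5. The equivalence

For perverse sheaves $A,A'$, put
$$h(A,A')=\sum_{i\ge0}\dim\operatorname{Hom}(A,A'[i])\,z^i\in\mathbb N[[z]].$$

**Proposition 5.1.** *Suppose that $G$ is semisimple and $V_K\cong\mathfrak g_K$. For all cuspidal equivariant perverse sheaves $A,A'$ on $V_s$,*
$$h(A,A')=\sum_c h(A,\Psi c)\,h(\Psi c,A'),\tag{2}$$
*where $c$ runs over the simple cuspidal perverse sheaves on $\mathcal N_\eta$.*

*Proof.* Let $\mathcal K=\Delta_!\Lambda$. On either fibre, the identity $\Delta^!(\mathbb DF\boxtimes F')=R\mathcal Hom(F,F')$ gives
$$\operatorname{Hom}^\bullet(\mathcal K,\mathbb DF\boxtimes F')=\operatorname{Hom}^\bullet(F,F').\tag{3}$$

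Apply Lemma 4.1 to the group $G\times G$ and the complex $\mathcal K_\eta$. The simple cuspidal perverse sheaves for $G\times G$ are the sheaves $\mathbb Dc\boxtimes c'$. By (3), the graded multiplicity space of $\mathbb Dc\boxtimes c'$ in $\mathcal K_\eta$ is dual to $\operatorname{Hom}^\bullet(c,c')$. This space is $\Lambda$ if $c=c'$ and zero otherwise. Therefore
$$\mathcal K_\eta\cong\mathcal K'\oplus\bigoplus_c\mathbb Dc\boxtimes c,$$
where $\mathcal K'$ lies in the thick subcategory generated by complexes induced from proper parabolics of $G\times G$.

Theorem 2.1 now gives
$$\mathcal K_s\cong\Psi\mathcal K'\oplus\bigoplus_c\mathbb D\Psi c\boxtimes\Psi c.$$
Since $\Psi$ commutes with induction, $\Psi\mathcal K'$ is orthogonal to the cuspidal complex $\mathbb DA\boxtimes A'$. Formula (3) on the special fibre and the Künneth formula yield (2). ∎

Say that a cuspidal datum $(L,c)$, or its block, *survives* if $\Psi c\neq0$.

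**Theorem 5.2.** *Let $V$ be of adjoint type for $G$.*

*(a) If $(G,c)$ survives, then $\Psi c$ is simple. For every $F\in\mathcal D_\eta$, the map $\operatorname{Hom}^\bullet(c,F)\to\operatorname{Hom}^\bullet(\Psi c,\Psi F)$ is bijective.*

*(b) Every simple cuspidal perverse sheaf on $\mathcal N_s$ is of the form $\Psi c$. If $G$ is semisimple and $V_K\cong\mathfrak g_K$, the same holds for every simple cuspidal perverse sheaf on $V_s$.*

*(c) The functor $\Psi$ kills the blocks that do not survive. It is an equivalence from the sum of the surviving blocks onto $\mathcal D_s$.*

*Proof.* We use induction on the semisimple rank. The case of a torus is clear.

*Step 1: restriction is t-exact on $\mathcal D_s$.* Let $L$ be a proper Levi subgroup. By (c) for $L$, every simple perverse sheaf on $\mathcal N_{L,s}$ has the form $\Psi A$ with $A$ simple perverse. By (Z1), $\operatorname{Ind}_P\Psi A=\Psi\operatorname{Ind}_PA$ is perverse. Thus $\operatorname{Ind}_P$ is t-exact on complexes with nilpotent support.

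Its right adjoint $\operatorname{Res}_P$ is then left t-exact, and its left adjoint $\operatorname{Res}'_P$ is right t-exact. The same holds for $P^-$, so by (H1) both functors are t-exact on $\mathcal D_s$. In particular, subquotients of cuspidal perverse sheaves on $\mathcal N_s$ are cuspidal.

*Step 2: (a) and (b) when $G$ is semisimple and $V_K\cong\mathfrak g_K$.* Suppose $\Psi c\ne0$, and put $h=h(\Psi c,\Psi c)$. By (2), $h\ge h^2$ coefficientwise. Since $h(0)\ge1$, this forces $h=1$. If $c'\ne c$ also survives, (2) gives $h(\Psi c,\Psi c')\ge2h(\Psi c,\Psi c')$. Hence $h(\Psi c,\Psi c')=0$.

Let $A$ be a simple subobject of $\Psi c$ and $A'$ a simple quotient. Both are cuspidal by Step 1. The constant term of (2) shows that $\operatorname{Hom}(A,A')\ne0$, so $A\cong A'$. The composite
$$\Psi c\twoheadrightarrow A'\cong A\hookrightarrow\Psi c$$
is a nonzero element of $\operatorname{End}(\Psi c)=\Lambda$. It is therefore invertible, and $\Psi c$ is simple.

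It is enough to check the second assertion of (a) for simple perverse $F$. We have just done this for cuspidal $F$. Any other simple $F$ is a summand of a properly induced complex, so both spaces vanish.

If $A$ is any simple cuspidal perverse sheaf on $V_s$, then (2) with $A'=A$ shows that $\operatorname{Hom}(A,\Psi c)\ne0$ for some $c$. Thus $A\cong\Psi c$, which proves (b).

*Step 3: (a) and (b) in general.* Let $R$ be the maximal central torus of $G$; it acts trivially on $V$. Put $G'=G/R$ and $V'=V\cap[\mathfrak g_K,\mathfrak g_K]$. Step 2 applies to $(G',V')$, whose nullcone is again $\mathcal N$.

Since $R$ is connected, $G$ and $G'$ have the same equivariant perverse sheaves on either fibre of $\mathcal N$. The notions of cuspidality also agree, since both are expressed by $\tilde q_!i^*$ on the underlying complex. The Leray–Hirsch theorem for $[\mathcal N/G]\to[\mathcal N/G']$, whose fibres are $BR$, gives
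$$\operatorname{Hom}^\bullet_G(A,A')=\operatorname{Hom}^\bullet_{G'}(A,A')\otimes\operatorname{Sym}(X^*(G)\otimes\Lambda).$$
Here characters act by their first Chern classes. These are defined over $\mathfrak o$, so the identity is compatible with $\Psi$. Hence (a) and (b) follow from Step 2.

*Step 4: full faithfulness.* If $\Psi c=0$, then $\Psi\operatorname{Ind}_Pc=0$, so $\Psi$ kills $\mathcal D_{L,c}$. If $(L,c)$ survives, then (1) and part (a) for $L$ show that
$$\operatorname{Hom}^\bullet(\operatorname{Ind}_Pc,F)\to\operatorname{Hom}^\bullet(\Psi\operatorname{Ind}_Pc,\Psi F)$$
is bijective for all $F\in\mathcal D_\eta$. Since $\operatorname{Ind}_Pc$ generates its block, $\Psi$ is fully faithful on the sum of the surviving blocks.

*Step 5: essential surjectivity.* First let $F$ be a simple perverse sheaf in a surviving block $(L,c)$. We claim that $\Psi F$ is simple. For $L=G$ this is (a).

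For $L\ne G$, part (c) for $L$ implies that $\mathcal N_{L,s}$ has finitely many simple equivariant perverse sheaves, and hence finitely many orbits. So $\Psi c$ is the intersection complex of a local system with finite monodromy. By the decomposition theorem [BBD], $\operatorname{Ind}_P\Psi c$ is semisimple. Its summand $\Psi F$ has endomorphism algebra $\Lambda$ by Step 4, so $\Psi F$ is simple.

Now let $A$ be a simple perverse sheaf in $\mathcal D_s$. If $A$ is cuspidal, it is in the image by (b). Otherwise, by Step 1, $\operatorname{Res}_PA$ is a nonzero perverse sheaf for some $P\ne G$. By induction it has a simple subobject $\Psi A_0$ with $A_0$ simple perverse. By adjunction, $A$ is a quotient of $\Psi\operatorname{Ind}_PA_0$. By (Z1) and the claim, the latter is a direct sum of simple objects of the form $\Psi F$. So $A$ is one of them.

The essential image is thus a full triangulated subcategory containing every simple perverse sheaf. It is all of $\mathcal D_s$. ∎

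**Corollary 5.3.** *The cone $\mathcal N_s$ has finitely many orbits, and its simple cuspidal perverse sheaves are clean.*

*Proof.* Distinct orbits have distinct intersection complexes, and $\mathcal D_s$ has only finitely many simple perverse sheaves.

The sheaf $c$ is the only simple perverse sheaf in $\mathcal D_{G,c}$. So $\Psi c$ is orthogonal on both sides to every other simple perverse sheaf in $\mathcal D_s$. It is therefore orthogonal to every complex supported on the boundary of its orbit. Hence its $*$-restriction and $!$-restriction to that boundary vanish. ∎

## 6. Which cuspidal sheaves survive

By Step 3 above, in deciding whether $(G,c)$ survives we may assume that $G$ is semisimple and $V$ is a lattice in $\mathfrak g_K$. We make this assumption in §§6.1–6.2.

### 6.1. Vanishing

The dual $V^*$ is again a lattice in $\mathfrak g_K$. The Fourier–Deligne transform takes simple equivariant perverse sheaves on $V_s$ to simple equivariant perverse sheaves on $V_s^*$. Up to shift, it exchanges $*$-pullback along a linear map with $!$-pushforward along its transpose. The annihilator of $V_U$ is $(V^*)_P$, so base change shows that the transform commutes with $\operatorname{Res}'_P$ up to shift. It therefore preserves cuspidality.

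Together with Theorem 5.2(b), applied to $V$ and $V^*$, this proves Theorem A(4).

**Proposition 6.1.** *If $p\mid f(G)$, there is no simple cuspidal perverse sheaf on $V_s$.*

*Proof.* Let $e_\alpha$ be Chevalley generators. With $\alpha,\beta$ running over the simple roots, consider the maps of weight spaces
$$\bigoplus_\alpha V_\alpha\xrightarrow{(e_{-\alpha})}V_0\xrightarrow{(e_\beta)}\bigoplus_\beta V_\beta.$$
All three modules are free of the same rank. Since $[e_\beta,[e_{-\alpha},e_\alpha]]=\langle\beta,\alpha^\vee\rangle e_\beta$, the composite has determinant $f(G)$. So one of the two maps is singular over $k$.

Suppose the second is singular, and take $v\ne0$ in its kernel. Since $j\beta$ is not a weight for $j\geq2$, the vector $v$ is fixed by the root subgroup $U_\beta$ for every simple $\beta$, and also by $T$. A vector fixed by a Borel subgroup of a connected group is fixed by that group. So $v$ is fixed by the Levi subgroup attached to each simple root, and hence by $G_s$. If instead the first map is singular, the same argument applied to its transpose gives a nonzero fixed vector in $V_s^*$.

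By Fourier transform we may therefore assume that $V_s$ has a fixed vector $v\ne0$. Translation by $v$ preserves simple cuspidal perverse sheaves, and all of these are supported on $\mathcal N_s$.

But $\mathcal N_s\cap(v+\mathcal N_s)=\emptyset$. Indeed, if $x$ and $x+v$ were both in $\mathcal N_s$, then $v\in\overline{G(x+v)}\subset\mathcal N_s$, which is impossible for a nonzero fixed vector. So no such sheaf exists. ∎

### 6.2. Nonvanishing

Let $E$ be a finite free $\mathfrak o$-module. Say that a local system on a dense open subset of $E_\eta$ has *good reduction* if, after a finite extension of $\mathfrak o$, it agrees generically with a local system on an open subscheme $Z\subset E$ with $Z_s\neq\emptyset$. By inverting a primitive polynomial, one can shrink $Z_\eta$ into any given dense open set while keeping $Z_s$ nonempty.

Good reduction is preserved by tensor products. A local system with finite monodromy of order prime to $p$ has good reduction. Indeed, the associated Galois cover is tamely ramified at the generic point of $E_s$. By Abhyankar's lemma, it becomes unramified there after adjoining a root of a uniformizer of $\mathfrak o$.

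Let $c=\mathrm{IC}(\mathcal O,\mathcal L)$ be cuspidal on $\mathcal N_\eta$. Let $\lambda$ be the cocharacter of $T$ given by the weighted Dynkin diagram of $\mathcal O$. It defines a parabolic $P_\lambda$ with Levi subgroup $L_\lambda$, and a grading $V=\bigoplus V(i)$. We recall three standard facts in characteristic zero.

* The set $V(2)^\circ=\mathcal O\cap V(2)_\eta$ is the open $L_\lambda$-orbit in $V(2)_\eta$.
* For $e\in V(2)^\circ$, the stabilizers of $e$ in $L_\lambda$, $P_\lambda$ and $G$ have the same component group $A(e)$.
* On generic fibres, the proper map $m:Y=G\times_{P_\lambda}V(\ge2)\to V$ is a resolution of $\overline{\mathcal O}$ and an isomorphism over $\mathcal O$.

Put $\mathcal L_2=\mathcal L|_{V(2)^\circ}$.

**Lemma 6.2.** *If $\mathcal L_2$ has good reduction, then $\Psi c\ne0$ and its support has dimension $\dim\mathcal O$.*

*Proof.* We may assume $G\neq1$. The projectivization of the vector bundle $Y$ is smooth and projective over $\mathfrak o$, and it maps to $\mathbb P(V)$. The top self-intersection number of the pulled-back hyperplane class is the same on both fibres. It is positive on the generic fibre. Hence $m_s$ is generically finite onto its image.

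Let $M$ be the extension by zero to $Y_\eta$ of $m^*\mathcal L$. By cleanness, $c$ is a shift of $m_*M$. So $\Psi c$ is a shift of $m_{s*}\Psi M$.

Over the big cell of $G/P_\lambda$, the scheme $Y$ is the product of that cell with $V(2)\times V(>2)$. There, $M$ is generically the pullback of $\mathcal L_2$. Good reduction implies that $\Psi M$ is a nonzero local system on a dense open subset $Y^\circ$ of the irreducible variety $Y_s$.

The fibre of $m_s$ over a general point of its image is finite and contained in $Y^\circ$. The stalk of $\Psi c$ at such a point is nonzero. So the support of $\Psi c$ is $m(Y_s)$, which has dimension $\dim\mathcal O$. ∎

**Lemma 6.3.** *If $p\nmid f(G)$, then $\mathcal L_2$ has good reduction.*

*Proof.* We may pass to the simply connected cover of $G$. The module $V(2)$ is a sum of root spaces, so it splits according to the simple factors, and $\mathcal L_2$ is an external product. Thus we may assume that $G$ is simple. Lusztig's classification of cuspidal pairs [Lu1, §§10–15] gives the following information.

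| Type | $f(G)$ | Cuspidal pairs |
|---|---|---|
| $A_{n-1}$ | $n$ | $A(e)=\mathbb Z/n$ |
| $B,C,D$ | $2$ or $4$ | $A(e)$ is a 2-group |
| $E_7$ | $2$ | $\mathcal L$ has monodromy of order 2 |
| $E_6$ | $3$ | $\mathcal O=E_6(a_3)$ and $A(e)=\mathbb Z/6$ |
| $G_2,F_4,E_8$ | $1$ | $\mathcal O=G_2(a_1),F_4(a_3),E_8(a_7)$; $A(e)=S_3,S_4,S_5$; $\mathcal L$ is the sign character |

The monodromy has order prime to $p$ unless $p=2$ and $G$ has type $G_2$, $F_4$, $E_6$ or $E_8$. In these four cases $A(e)$ has a unique character of order two, and it suffices to prove that the corresponding local system has good reduction. So it suffices to construct *some* $L_\lambda$-equivariant rank one local system of order exactly two, with good reduction, on a dense open subset of $V(2)_\eta$.

We use covers familiar from the parametrization of field extensions of small degree [WY]. Recall that if a stable lattice has irreducible reduction, then all stable lattices in the same module are homothetic.

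*Types $E_8$ and $E_6$.* In type $E_8$, the derived group of $L_\lambda$ is $SL_4\times SL_5$, and $V(2)\cong\mathfrak o^4\otimes\bigwedge^2\mathfrak o^5$. In type $E_6$ it is $SL_2^3$, and $V(2)$ has a direct summand $\mathfrak o^2\otimes(\mathfrak o^2\otimes\mathfrak o^2)$. These integral identifications hold because the reductions are irreducible.

In the first case, a general element determines a $\mathbb P^3\subset\mathbb P^9$, which meets $\mathrm{Gr}(2,5)$ in five points. In the second, it determines a line in $\mathbb P^3$, which meets $\mathbb P^1\times\mathbb P^1$ in two points. By Bertini's theorem, the open locus where the intersection is transverse meets the special fibre.

Over this locus the intersection is an equivariant finite étale cover. In characteristic zero its monodromy is the full symmetric group, by the monodromy theorem for general linear sections [ACGH, III.1]. Its sign local system has the required properties.

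*Type $G_2$.* Here $V(2)$ is the space of binary cubic forms, since this $SL_2$-module is irreducible in characteristic 2. The locus of cubics with distinct roots meets the special fibre. Over it, the roots form a finite étale cover with geometric monodromy $S_3$. Take its sign local system $\mathcal E$.

*Type $F_4$.* Here $V(2)=\mathfrak o^2\otimes Q$, where $Q$ is an $SL_3$-stable lattice of ternary quadratic forms. The lattice $Q$ is the sum of its weight spaces and is stable under the Weyl group. After scaling, it therefore consists of the forms
$$\sum_i a_ix_i^2+\gamma(b_1x_2x_3+b_2x_1x_3+b_3x_1x_2),\qquad a_i,b_i\in\mathfrak o,$$
for some $\gamma\in K^\times$. Stability under $x_1\mapsto x_1+x_2$ gives $\gamma\in\mathfrak o$ and $2/\gamma\in\mathfrak o$.

The half-discriminant divided by $\gamma^2$ is then the integral $SL_3$-invariant
$$\delta=(2/\gamma)^2a_1a_2a_3+\gamma b_1b_2b_3-\sum_i a_ib_i^2.$$
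Sending $(Q_1,Q_2)$ to $\delta(uQ_1+vQ_2)$ gives an equivariant $\mathfrak o$-morphism from $V(2)$ to the space of binary cubics in $u,v$.

This morphism has a section. Take $a_3=b_3=0$, $b_1=u$ and $b_2=v$, and note that every cubic is uniquely $-a_1u^2-a_2v^2$ with $a_1,a_2$ linear forms. So the pullback of $\mathcal E$ is defined on an open set that meets the special fibre, and it is nontrivial on the geometric generic fibre. ∎

### 6.3. Proof of Theorem A

Apply Proposition 6.1 and Lemmas 6.2 and 6.3 to each Levi subgroup. They show that $(L,c)$ survives if and only if $p\nmid f(L)$.

Part (1) is now Theorem 5.2(c), together with §4.1. Part (2) follows from (1), (Z1) and Corollary 5.3. Part (3) follows from Theorem 5.2, Corollary 5.3 and Lemma 6.2. Part (4) was proved in §6.1. ∎

## 7. Springer fibres, sheets and rational orbits

Let $\nu=\dim G/B$, and let $\mu:G\times_BV^+\to V$ be the Springer map. Put $\mathcal S=\mu_*\Lambda$ and $\mathcal B_x=\mu^{-1}(x)$. In this section we use the usual perverse normalization on $V_s$. By Theorem A, $\mathcal S_s[2\nu]=\Psi\mathcal S_\eta[2\nu]$ is a semisimple perverse sheaf with endomorphism algebra $\Lambda[W]$. Its summands are exactly the simple objects of one block.

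For $\mathfrak g$ and $\mathfrak g^*$, the following dimension formula was known from the classifications.

**Proposition 7.1.** *For every orbit $\mathcal O=Gx\subset\mathcal N_s$, the sheaf $\mathrm{IC}(\mathcal O,\Lambda)$ is a summand of $\mathcal S_s[2\nu]$, and*
$$\dim\mathcal O=2\nu-2\dim\mathcal B_x.$$

*Proof.* Let $j$ be the inclusion of $\mathcal O$. The complex $j_*\Lambda$ has endomorphism algebra $\Lambda$, so it lies in a single block. It receives a nonzero map from a shift of $\mathrm{IC}(\mathcal O,\Lambda)$.

It also receives a nonzero map from a shift of $\mathcal S_s$. Indeed, the top cohomology sheaf of $j^*\mathcal S_s$ is the permutation local system on the top-dimensional components of $\mathcal B_x$, and this has a constant quotient.

So $\mathrm{IC}(\mathcal O,\Lambda)$ lies in the block of $\mathcal S_s$, which proves the first assertion. It follows that $H^{2\nu-\dim\mathcal O}(\mathcal B_x)\ne0$. The higher cohomology groups vanish by perversity, and the formula follows. ∎

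Consequently, if $b=\dim\mathcal B_x$, then
$$E_x=H^{2b}(\mathcal B_x)^{Z_G(x)}$$
is the multiplicity space of $\mathrm{IC}(\mathcal O,\Lambda)$ in $\mathcal S_s[2\nu]$. It is an irreducible $W$-module, and it determines $\mathcal O$.

### Proof of Theorem C

Take $V=\mathfrak g$, and let $\Sigma$ be a sheet whose orbits have dimension $d$. It is stable under $G_s\times\mathbb G_m$.

*Existence.* We follow [BK]. Suppose that $y\in\Sigma$ is not nilpotent. Choose a homogeneous invariant $\phi$ of positive degree with $\phi(y)\ne0$. The irreducible cone $Z=\overline{k^\times Gy}$ has dimension $d+1$.

For any other homogeneous invariant $\phi'$ of positive degree, $(\phi')^{\deg\phi}$ is a constant multiple of $\phi^{\deg\phi'}$ on $Z$. Hence $Z\cap\mathcal N_s=Z\cap\{\phi=0\}$, which has dimension $d$. By finiteness it contains an orbit of dimension $d$. This orbit lies in $\overline\Sigma$, and so in $\Sigma$.

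*Uniqueness.* Put $b=\nu-d/2$, an integer by existence and Proposition 7.1. For any $y\in\mathfrak g_s$, let $\mathcal B_y=\{gB:g^{-1}y\in\mathfrak b\}$. For nilpotent $y$ this agrees with the earlier definition.

We first show that $\dim\mathcal B_y\ge b$ for $y\in\Sigma$. After conjugation, $y$ has Jordan decomposition $y'+y''$ with semisimple part $y'\in\mathfrak t$. The group $H=Z_G(y')^\circ$ is reductive, $y''\in\operatorname{Lie}H$, and $\dim Z_H(y'')=\dim Z_G(y)$. The variety $\mathcal B_y$ contains the Springer fibre of $y''$ for $H$. By Proposition 7.1 for $H$, that fibre has dimension $(\dim Z_G(y)-\dim T)/2=b$.

Let $\mathcal G$ be the pushforward of $\Lambda$ along $G\times_B\mathfrak b\to\mathfrak g$. In characteristic zero, $W$ acts on $\mathcal G_\eta$, and the restriction map $\mathcal G_\eta\to\mathcal S_\eta$ induces the isomorphism $\Lambda[W]\cong\operatorname{End}(\mathcal S_\eta)$ [BM]. Applying $\Psi$ gives an action on $\mathcal G_s$ that is compatible with the action on $\mathcal S_s=\mathcal G_s|_{\mathcal N_s}$.

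For each $y\in\mathfrak g_s$, the restriction map
$$H^{2b}(G_s/B_s)=H^{2b}(\mathfrak g_s,\mathcal G_s)\longrightarrow\mathcal H^{2b}(\mathcal G_s)_y=H^{2b}(\mathcal B_y)$$
is therefore $W$-equivariant. Let $J_y$ be its kernel. It has the following properties.

* If $y\in\Sigma$, then $J_y$ is a proper submodule, because the $b$-th power of an ample class is nonzero on $\mathcal B_y$.
* If $x\in\Sigma$ is nilpotent, the image of the map is a nonzero submodule of $E_x$. So $J_x$ is a maximal submodule, with quotient $E_x$.
* For any $x$, we have $J_x\subset J_y$ for all $y$ in a Zariski neighbourhood of $x$, because a section that vanishes in a stalk vanishes nearby.

Let $x,x'\in\Sigma$ be nilpotent. Since $\Sigma$ is irreducible, some $y\in\Sigma$ lies in both neighbourhoods. Maximality gives $J_x=J_y=J_{x'}$. Thus $E_x\cong E_{x'}$, so $x$ and $x'$ are conjugate. ∎

Finally, we recover the orbit counts of [X1], and their exceptional analogues, without computing any orbit.

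**Corollary 7.2.** *Let $G$ be split, simple and adjoint over $\mathbb F_q$, with $p$ bad. The number of nilpotent $G(\mathbb F_q)$-orbits in $\mathfrak g(\mathbb F_q)$, and also in $\mathfrak g^*(\mathbb F_q)$, is $|\operatorname{Irr}W|+1$ in types $G_2,F_4,E_8$, and $|\operatorname{Irr}W|$ otherwise.*

*Proof.* By Lusztig's list [Lu1], the only cuspidal data with $p\nmid f(L)$ are the one with $L=T$ and, in types $G_2,F_4,E_8$, one with $L=G$. So by Theorem A the stated number counts the pairs $(\mathcal O,\mathcal L)$ over $\bar{\mathbb F}_q$.

Every pair is Frobenius-stable. For the cuspidal pair this follows from its uniqueness. For the others, $\operatorname{End}(\mathcal S_s)=\Lambda[W]$ acts faithfully on $H^\bullet(V_s,\mathcal S_s)=H^\bullet(G_s/B_s)$, by specialization from characteristic zero, where this is the regular representation. Frobenius acts by a scalar in each degree of this cohomology. It therefore acts trivially on $\operatorname{End}(\mathcal S_s)$ and fixes each isomorphism class of simple summand.

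By Lang's theorem, the number of rational orbits equals the number of Frobenius-stable pairs. ∎
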